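# Divergence on planar curves: a short proof of the Khintchine type theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beresnevich, Dickinson and Velani proved that every $C^{(3)}$ non-degenerate planar curve is of Khintchine type for divergence. We prove this in about a page, using only Minkowski's linear forms theorem and the fact that disjoint subintervals of a bounded interval have finite total length. No non-divergence estimate, ubiquitous system or Borel–Cantelli argument is needed. Curvature plays no role, and the same proof shows that every $C^{1,\alpha}$ submanifold of $\mathbb R^n$ of positive dimension is of Khintchine type for divergence. This includes all affine subspaces of positive dimension.

## 1. Introduction

Simultaneous Diophantine approximation asks how well a point of $\mathbb R^n$ can be approximated by rational points $\mathbf p/q$. For a typical point of the whole space, Khintchine's theorem gives the answer. For a typical point of a curve the question is harder, since only the rational points very near the curve can contribute. The existing proofs therefore begin by showing that these points are plentiful and evenly spread. We show that the divergence theorem can be proved without this information.

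### 1.1 Background and the problem

*Approximation in $\mathbb R^n$.* An *approximating function* is a positive, non-increasing function $\psi$ on $\mathbb N$. We write $\|y\|$ for the distance from $y$ to $\mathbb Z$, and $|X|$ for the Lebesgue measure of $X\subset\mathbb R$. Let $\mathcal S_n(\psi)$ be the set of $\mathbf y\in\mathbb R^n$ such that
$$\max_{1\le i\le n}\|qy_i\|<\psi(q)\qquad\text{for infinitely many } q\in\mathbb N.$$

**Khintchine's Theorem.** *The set $\mathcal S_n(\psi)$ is null if $\sum\psi(q)^n$ converges, and has full measure if the sum diverges.*

*Approximation on manifolds.* A submanifold $\mathcal M\subset\mathbb R^n$ is of *Khintchine type for divergence* if, for every approximating function with $\sum\psi(q)^n=\infty$, almost every point of $\mathcal M$ lies in $\mathcal S_n(\psi)$. Here "almost every" refers to the induced measure on $\mathcal M$. The problem is to decide which manifolds have this property.

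### 1.2 The Khintchine type theory

The first result for curves was the main theorem of Beresnevich, Dickinson and Velani [BDV, Theorem 1]. It treats graphs of functions $f\in C^{(3)}$ with $f''\ne0$ almost everywhere, and is contained in the following statement.

**Theorem 1.** *Let $\psi$ be an approximating function with $\sum\psi(q)^2=\infty$. Let $f$ be a function on an interval $I_0$ with locally Lipschitz derivative. Then $(x,f(x))\in\mathcal S_2(\psi)$ for almost every $x\in I_0$.*

A curve is locally a graph over one of the two axes, so we obtain:

**Corollary.** *Every $C^{(2)}$ planar curve is of Khintchine type for divergence.*

The theorem of [BDV] has been extended several times. Beresnevich and Zorin [BZ] treated planar curves with $f'$ locally bi-Lipschitz. In higher dimensions, Beresnevich [B] treated analytic non-degenerate manifolds, Beresnevich, Vaughan, Velani and Zorin [BVVZ] non-degenerate curves, and Beresnevich and Datta [BD] all non-degenerate manifolds.

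### 1.3 Rational points near a curve

The proof in [BDV] has three parts.

1. Minkowski's theorem, applied to a box aligned with the tangent at $(x,f(x))$, produces a rational point near the curve with denominator $q\le Q$.
2. A theorem of Bernik, Kleinbock and Margulis [BKM], which rests on quantitative non-divergence [KM], shows that $q$ is comparable to $Q$ for most $x$. This is where curvature is used.
3. The rational points then form a ubiquitous system. Full measure follows from a quasi-independence estimate, the divergence Borel–Cantelli lemma and the density theorem.

Huxley's upper bound for rational points near curves is also used, to normalize $\psi$. The proofs in [BZ, B, BVVZ, BD] rework these parts, but all retain non-divergence and ubiquity. In return they give lower bounds for the number of rational points, which the argument of §2 does not.

We keep part 1 and dispense with the rest. Suppose that the box has length $\lambda$ and thickness $\delta\le\psi(Q)$. The fraction $p/q$ it produces lies within $\lambda/q$ of $x$, and it removes from the exceptional set an interval of radius $\psi(q)/q\ge\delta/q$. The ratio of radius to distance is at least $\delta/\lambda$, *however small $q$ is*. So small denominators need not be excluded, provided that the removed intervals are not counted too often. To ensure this, we merge overlapping intervals and label each resulting component by its least denominator. One interchange of summation then finishes the proof.

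*Related work.* Beresnevich, Lee, Vaughan and Velani [BLVV] used part 1 without part 2 to obtain a Dirichlet type theorem, and dimension bounds, on arbitrary $C^{(2)}$ manifolds. Step 3 below is a version of their Theorem 4. Beresnevich, Datta, Ghosh and Ward [BDGW] showed, also without curvature, that badly approximable points are null on such manifolds. Closest to our argument is that of Koivusalo and Ward [KW]. They use the above ratio for $\psi(q)=\varepsilon q^{-1/n}$ to prove that the exceptional set is mean porous. Studying a closed set through its complementary intervals is classical; compare [BT] and the Marcinkiewicz integral [St, Chapter I]. What appears to be new is the count in Step 4, which together with the scales of Step 2 handles every divergent sum.

## 2. Proof of Theorem 1

We use the following classical fact [C, Appendix B].

**Minkowski's Theorem.** *Let $L_1,\dots,L_k$ be real linear forms in $k$ variables with determinant $\pm1$, and let $c_1,\dots,c_k>0$ have product $1$. Then some non-zero integer point satisfies $|L_i|\le c_i$ for all $i$.*

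**Step 1. The exceptional set.** We may assume that $\psi(q)\to0$, since otherwise $\mathcal S_2(\psi)=\mathbb R^2$ by Dirichlet's theorem. It suffices to work on a compact interval $I\subset I_0$. Continue $f|_I$ to $\mathbb R$ along its tangents at the endpoints of $I$. Then there is $M>0$ such that
$$|f'(x)|\le M,\qquad |f(y)-f(x)-f'(x)(y-x)|\le M(y-x)^2\qquad(x,y\in\mathbb R).\tag{1}$$
We shall prove that the closed set
$$E:=\big\{x\in I:\ \max(\|qx\|,\|qf(x)\|)\ge(2M+1)\psi(q)\ \text{ for all } q\in\mathbb N\big\}$$
is null. To see that this suffices, let $x\in I$ be irrational with $(x,f(x))\notin\mathcal S_2(\psi)$. Then $\max(\|qx\|,\|qf(x)\|)/\psi(q)$ is positive for all $q$ and at least $1$ for all large $q$. Hence, for some $k\in\mathbb N$, the point $x$ lies in the set $E$ formed with $\psi/k$ in place of $\psi$. Each $\psi/k$ satisfies the same hypotheses as $\psi$.

**Step 2. The scales.** For $t\in\mathbb N$ let $\delta_t:=2^{-t}$, and let $Q_t$ be the number of $q\in\mathbb N$ with $\psi(q)\ge\delta_t$. By monotonicity,
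$$q\le Q_t\iff\delta_t\le\psi(q).\tag{2}$$
Therefore
$$\sum_tQ_t\delta_t^2=\sum_q\ \sum_{t:\,\delta_t\le\psi(q)}\delta_t^2\ \ge\ \frac14\sum_{q:\,\psi(q)\le1}\psi(q)^2=\infty.$$
Let $T:=\{t:Q_t\ge\delta_t^{-3/2}\}$. For $t\notin T$ we have $Q_t\delta_t^2<2^{-t/2}$, so the sum over $T$ still diverges. For $t\in T$ put $\lambda_t:=1/(Q_t\delta_t)$. Then
$$\lambda_t^2\le\delta_t<1\quad(t\in T)\qquad\text{and}\qquad\sum_{t\in T}\frac{\delta_t}{\lambda_t}=\infty.\tag{3}$$

**Step 3. Every point of $E$ is near a hole.** For $(p,q)\in\mathbb Z\times\mathbb N$ let
$$H(p,q):=\{y\in\mathbb R:\ |qy-p|<\psi(q)\}.$$
Call this interval a *hole with denominator $q$* if it misses $E$ and its centre $p/q$ is within distance $1$ of $I$. We claim that

> for every $x\in E$ and $t\in T$ there is a hole $H(p,q)$ with $q\le Q_t$ and $|x-p/q|\le\lambda_t/q$.

By Minkowski's theorem there is a non-zero $(q,p,r)\in\mathbb Z^3$ with
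$$|q|\le Q_t,\qquad|qx-p|\le\lambda_t,\qquad|qf(x)-f'(x)(qx-p)-r|\le\delta_t.\tag{4}$$
As $\lambda_t,\delta_t<1$, the value $q=0$ would force $p=0$ and then $r=0$. After a change of sign we thus have $1\le q\le Q_t$. Applying (1) with $y=p/q$, and then (3) and (2), we get
$$|qf(p/q)-r|\le\delta_t+M\lambda_t^2/q\le(M+1)\delta_t\le(M+1)\psi(q).$$
Since $|f'|\le M$, every $y\in H(p,q)$ satisfies $|qf(y)-r|<(2M+1)\psi(q)$ as well as $|qy-p|<\psi(q)$. So $H(p,q)$ misses $E$. Finally $|x-p/q|\le\lambda_t/q<1$, and the claim follows.

**Step 4. The count.** The union $V$ of all the holes is a bounded open set disjoint from $E$. Let $U$ run through its component intervals, and let $q_U$ be the least denominator of a hole contained in $U$. Then
$$\sum_U\frac{2\psi(q_U)}{q_U}\le\sum_U|U|=|V|<\infty.\tag{5}$$

Let $t\in T$ and $x\in E$, and let $U$ contain the hole $H(p,q)$ given by Step 3. Then $q_U\le q\le Q_t$, and $x$ is within $\lambda_t/q\le\lambda_t/q_U$ of $U$. But $x\notin U$, so $x$ lies in one of the two closed intervals of length $\lambda_t/q_U$ adjoining $U$. Hence
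$$|E|\le\sum_{U:\,q_U\le Q_t}\frac{2\lambda_t}{q_U}.$$
Multiply by $\delta_t/\lambda_t$ and sum over $t\in T$. By (2) and (5),
$$\sum_{t\in T}\frac{\delta_t}{\lambda_t}\,|E|\ \le\ \sum_U\frac2{q_U}\sum_{t:\,\delta_t\le\psi(q_U)}\delta_t\ \le\ \sum_U\frac{4\psi(q_U)}{q_U}\ \le\ 2|V|<\infty.$$
By (3), this forces $|E|=0$. ♠

The proof of the main theorem is now complete. The rest of the paper gives further uses of the method.

## 3. Generalizations

### 3.1 Arbitrary manifolds

Let $0<\alpha\le1$. A submanifold of $\mathbb R^n$ is of class $C^{1,\alpha}$ if locally, after permuting coordinates, it is the graph of a map whose derivative is Hölder continuous with exponent $\alpha$.

**Theorem 2.** *Every $C^{1,\alpha}$ submanifold of $\mathbb R^n$ of positive dimension is of Khintchine type for divergence.*

This contains the homogeneous Lebesgue measure divergence theorems of [B, BVVZ, BD]. It also proves the conjecture that all affine subspaces of positive dimension are of Khintchine type for divergence. That conjecture is stated, with partial results, by Ramírez, Simmons and Süess [RSS] and by Alvey [A], and it is among the questions listed by Huang [H].

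**Proof.** Write the manifold locally as a graph over a box in $\mathbb R^d$, and fix the last $d-1$ variables. By Fubini's theorem it suffices to treat a $C^{1,\alpha}$ curve $(x,\mathbf f(x))$ with $\mathbf f:I\to\mathbb R^{n-1}$. We repeat §2, using the maximum norm on $\mathbb R^{n-1}$.

In Step 1, the last bound in (1) becomes $M|y-x|^{1+\alpha}$.

In Step 2, the same calculation gives $\sum Q_t\delta_t^n=\infty$. Put $\lambda_t:=1/(Q_t\delta_t^{n-1})$ when $Q_t\ge1$, and let $T$ be the set of such $t$ with $\lambda_t^{1+\alpha}\le\delta_t$. For $t\notin T$ we have $Q_t\delta_t^n<\delta_t^{\alpha/(1+\alpha)}$. Hence $\sum_{t\in T}\delta_t/\lambda_t=\sum_{t\in T}Q_t\delta_t^n=\infty$.

In Step 3, the last inequality of (4) is imposed for each coordinate of $\mathbf f$, with $\mathbf r\in\mathbb Z^{n-1}$. Minkowski's theorem applies because $Q_t\lambda_t\delta_t^{n-1}=1$. The Taylor error is at most $Mq(\lambda_t/q)^{1+\alpha}\le M\delta_t$, as before.

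Step 4 is unchanged. ♠

### 3.2 Hausdorff measure

In [BDV] the main theorem has a companion for the $s$-dimensional Hausdorff measure $\mathcal H^s$. It is Theorem 3 there, stated for $f\in C^{(3)}$; the smoothness was lowered in [BZ].

**Theorem 3.** *Let $f\in C^{(2)}(I_0)$ with $f''\not\equiv0$, and let $\mathcal C_f$ be its graph. If $1/2<s<1$ and the approximating function $\psi$ satisfies $\sum q^{1-s}\psi(q)^{1+s}=\infty$, then $\mathcal H^s(\mathcal C_f\cap\mathcal S_2(\psi))=\infty$.*

Here the holes have radius $(\psi(q)/q)^s$, and the ratio in §1.3 deteriorates for small $q$. We therefore do exclude small denominators, using curvature. The appendix does this by elementary means and then repeats the count.

## Appendix: Proof of Theorem 3

Fix a compact interval $I$ on which $f''\neq0$. Extend $f|_I$ to $\mathbb R$ by keeping $f''$ constant on each side of $I$, so that $|f''|\asymp1$. Implied constants depend only on $f$, $I$ and $s$. For vectors, $|\cdot|$ is the Euclidean norm.

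### A.1 An auxiliary lemma

For $v=(q,p,r)$ put
$$F_v(x):=q+px+rf(x),\qquad G_v(x):=qf(x)-f'(x)(qx-p)-r.$$
Given $Q,\delta>0$, define matrices $A=A(x)$ and $A^*=A^*(x)$ by
$$Av:=\Big(\frac qQ,\ Q\delta(qx-p),\ \frac{G_v(x)}\delta\Big),\qquad A^*v:=\Big(QF_v(x),\ -\frac{F_v'(x)}{Q\delta},\ -\delta r\Big).$$
Direct calculation gives $\det A=1$ and $Au\cdot A^*v=u\cdot v$. Hence
$$Au\times Av=A^*(u\times v),\qquad A^*u\times A^*v=A(u\times v).\tag{6}$$
Let $X(\varepsilon)$ be the set of $x\in I$ such that $\min(|Av|,|A^*v|)<\varepsilon$ for some non-zero $v\in\mathbb Z^3$.

**Lemma.** *If $Q$ and $1/\delta$ are large enough in terms of $f$ and $I$, then $|X(\varepsilon)|\ll\varepsilon^{1/6}$ for $0<\varepsilon\le1/8$.*

Estimates of this kind are known from [BKM, BZ]. The proof below combines a sublevel estimate, as in [KM], with Sprindžuk's division into essential and inessential intervals [Sp].

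**Proof. Step 1.** Let $g(x)$ be a coordinate of $Av$ or $A^*v$, let $J\subset I$ be an interval, and suppose that $m:=\sup_J|g|>0$. We claim that
$$S:=\{x\in J:|g(x)|\le\eta m\}\quad\text{satisfies}\quad|S|\ll\eta^{1/2}|J|.\tag{7}$$
We have $G_v'=-f''\cdot(qx-p)$ and $F_v''=rf''$. If $r\ne0$, then $F_v'$ has a real zero $x_1$, and $|F_v'|\asymp|r(x-x_1)|$. So in every case $|g'|\asymp|\ell|$ for some affine function $\ell$.

We may assume that $\eta\le1/2$ and $|S|>0$. Then $g$ varies by at least $m/2$ on $J$, so $\sup_J|\ell|\gg m/|J|$. As $\ell$ is affine, the inequality $|\ell|\le\tau\sup_J|\ell|$ holds on a subset of $J$ of measure at most $4\tau|J|$. Taking $\tau=|S|/(8|J|)$ gives $\int_S|g'|\gg m|S|^2/|J|^2$. On the other hand, $g'$ changes sign at most once, so $\int_S|g'|\le4\eta m$. This proves (7).

**Step 2.** Since $f''\ne0$, both $\max_I|F_v|$ and $\max_I|G_v|$ are norms in $v\in\mathbb R^3$. So for large $Q$ and $1/\delta$, every non-zero integer vector has $\max_I|Av|\ge1$ and $\max_I|A^*v|\ge1$.

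Let $\varepsilon\le1/2$. For each pair $\pm v$ of primitive integer vectors, list the components $J$ of $\{x\in I:|Av|<\varepsilon^2\}$. None is the whole of $I$, so $|Av|=\varepsilon^2$ at an endpoint of each $J$. Apply (7) to the largest coordinate at that endpoint. It shows that $|Av|<\varepsilon^3$ on a subset of $J$ of measure $\ll\varepsilon^{1/2}|J|$.

By (6), a point lying in two of the listed intervals belongs to $X(\varepsilon^4)$. Hence the intervals with $|J\cap X(\varepsilon^4)|\le|J|/2$ have total length at most $2|I|$. The union of the others has measure at most $4|X(\varepsilon^4)|$, because a finite family of intervals has a subfamily with the same union covering no point more than twice. The same reasoning applies to $A^*$, and so
$$|X(\varepsilon^3)|\le C\varepsilon^{1/2}+8|X(\varepsilon^4)|,\qquad C=C(f,I).$$
For fixed $Q$ and $\delta$, the inverses of $A$ and $A^*$ are bounded on $I$, so $X(\varepsilon)$ is empty for all small $\varepsilon$. Iteration therefore gives, for $\varepsilon\le1/8$,
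$$|X(\varepsilon)|\le C\sum_{k\ge0}8^k\varepsilon^{(4/3)^k/6}\ll\varepsilon^{1/6}.\qquad♠$$

### A.2 Completion of the proof

Write $B(x,\varrho)$ for the open interval with centre $x$ and radius $\varrho$. We use the following case of a theorem of Beresnevich and Velani [BV].

**Mass Transference Principle.** *Let $0<s<1$, $x_i\in I$ and $0<\varrho_i\to0$. If almost every point of $I$ lies in $\limsup B(x_i,\varrho_i^s)$, then $\mathcal H^s(I\cap\limsup B(x_i,\varrho_i))=\infty$.*

Let $\mathcal R$ be the set of $(p,q)\in\mathbb Z\times\mathbb N$ with $p/q\in I$ and $\|qf(p/q)\|\le2\psi(q)$. Fix $N\in\mathbb N$, and now put
$$V:=\bigcup_{(p,q)\in\mathcal R,\ q\ge N}B\big(p/q,(\psi(q)/q)^s\big),\qquad E:=I\setminus V.$$
It suffices to show that $|E|=0$ for every $N$. Indeed, the principle then gives $\mathcal H^s(\mathcal C_f\cap\mathcal S_2(K\psi))=\infty$ with $K:=3+\max_I|f'|$, and we apply this to $\psi/K$.

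This time take
$$Q_t:=2^t,\quad\delta_t:=\min\{\psi(2^t),2^{-t/2}\},\quad\lambda_t:=\frac1{Q_t\delta_t},\quad w_t:=\Big(\frac{\delta_t}{Q_t}\Big)^s,\quad\kappa_t:=Q_t^{2-s}\delta_t^{1+s}.$$
Then $\sum\kappa_t=\infty$, by condensation and because $\kappa_t\ge1$ whenever $\delta_t\ne\psi(2^t)$. If $\lambda_t>1/t$, then $\kappa_t\le t^22^{t(1-2s)}$. So the sum over $T:=\{t:\lambda_t\le1/t\}$ still diverges.

Suppose that $|E|>0$. If (4) has a non-zero solution with $|q|\le\varepsilon^3Q_t$, then $x\in X(2\varepsilon)$ for the parameters $Q=\varepsilon^2Q_t$ and $\delta=\delta_t/\varepsilon$. By the Lemma, we can fix $\varepsilon$ so that these $x$ have measure at most $|E|/4$ for all large $t$. For every other $x\in E$, Minkowski's theorem solves (4) with $\varepsilon^3Q_t<q\le Q_t$. For large $t\in T$ this gives $q\ge N$ and
$$|x-p/q|\le\rho_t:=\frac{\lambda_t}{\varepsilon^3Q_t},\qquad\|qf(p/q)\|\le\delta_t+O(\lambda_t^2/q)=\delta_t\big(1+O(\varepsilon^{-3}\lambda_t^3)\big)\le2\psi(q).$$
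Thus $(p,q)\in\mathcal R$ unless $x$ is within $\rho_t$ of an endpoint of $I$, and $\rho_t\to0$ along $T$.

Hence, for all $t\in T$ beyond some $t_0$, at least half of $E$ lies within $\rho_t$ of the components $U$ of $V$ with $|U|\ge w_t$. As $E$ misses $V$,
$$|E|\le4\rho_t\,\#\{U:|U|\ge w_t\}.$$
Multiply by $w_t/\rho_t=\varepsilon^3\kappa_t$ and sum. Since $w_{t+1}\le2^{-s}w_t$, we obtain
$$\varepsilon^3|E|\sum_{t\in T,\ t>t_0}\kappa_t\ \le\ 4\sum_U\ \sum_{t:\,w_t\le|U|}w_t\ \ll\ |V|<\infty,$$
a contradiction. ♠
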